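\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\F}{\mathrm{F}}
\DeclareMathOperator{\tr}{tr}

\title{\bf Semidefinite Approximation of the Matrix Cube Problem\\ with a Fourth-Root Tightness Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The matrix cube problem asks whether a $D\times D$ linear matrix inequality stays valid when $m$ parameters vary independently in intervals. It is a basic problem of robust optimization and control, and it is NP-hard. The semidefinite approximation of Ben-Tal and Nemirovski determines the admissible size of the intervals within a factor $O(\min(m,D)^{1/2})$, and the exponent $1/2$ is sharp for their construction. We show that the exponent can be halved. For every $\varepsilon>0$, a fixed level of the matrix sum-of-squares hierarchy, which is a semidefinite program of polynomial size, is tight within $C_\varepsilon\min(m,D)^{1/4}D^{\varepsilon}$ on every instance. In particular the factor is $O(D^{1/4+\varepsilon})$ for any number of parameters. The analysis follows a power iteration through the Frobenius norm of its second moment matrix. It rests on a new comparison between fourth and second pseudo-moments of arbitrary polynomial maps. Under the tensor PCA conjecture, no polynomial-time algorithm achieves an exponent smaller than $1/4$.
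\end{abstract}

\section{Introduction}

Linear matrix inequalities (LMIs) are a standard modeling tool in control, structural design and combinatorial optimization. Their coefficients are rarely known exactly, and often all that is available is an interval for each uncertain parameter. One then needs the inequality to hold for all parameter values at once \cite{BEN}. The same requirement appears in quantum information, where it describes the classical bound of a steering inequality with two-outcome measurements \cite{BN}.

We study this requirement in the form given by Ben-Tal and Nemirovski \cite{BTN}. For real symmetric $D\times D$ matrices $A_0,\dots,A_m$ and a radius $\rho\ge0$, the \emph{matrix cube problem} is to decide whether
\begin{equation}\label{eq:cube}
A_0+\rho\sum_{a=1}^m x_aA_a\succeq0\qquad\text{for all }x\in[-1,1]^m .
\end{equation}
The problem is NP-hard, so one looks for a tractable sufficient condition. Such a condition is \emph{tight within a factor $\vartheta$} if it is satisfied whenever \eqref{eq:cube} holds with radius $\vartheta\rho$.

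The matrix cube theorem of \cite{BTN} provides a system of LMIs that is tight within $\frac{\pi}{2}\sqrt{\mu}$, where $\mu\le D$ is the largest rank among $A_1,\dots,A_m$. The same system is tight within $\sqrt m$ \cite{PSS,BN}. Helton, Klep, McCullough and Schweighofer \cite{HKMS} determined its exact worst-case factor for each $D$, which has order $\sqrt D$. That lower bound concerns one particular system. It leaves open whether some other tractable condition loses a smaller power of the dimension. To our knowledge, none was known.

We prove that the matrix sum-of-squares hierarchy \cite{SH} provides such a condition. For each $\varepsilon>0$ there is a level, independent of $m$ and $D$, at which it is tight within
\[
C_\varepsilon\,\min(m,D)^{1/4}D^{\varepsilon}.
\]
No assumption is made on the matrices. The condition is jointly convex in $A_0,\dots,A_m$, so it can replace \eqref{eq:cube} inside a design problem.

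The difficulty is that the dual objects of the hierarchy, called pseudo-expectations, need not come from probability distributions. Their second moments can be matched by a Gaussian vector, and this is what underlies the square-root bounds. A fourth root calls for control of fourth moments. We show that the Frobenius norm of a fourth pseudo-moment tensor is bounded, up to $D^{\varepsilon}$, by the squared Frobenius norm of a second pseudo-moment matrix of the same polynomial map.

The paper thus makes two contributions. The first is the exponent $1/4$ for the matrix cube problem, together with a matching conditional lower bound. The second is the moment comparison, which does not refer to the matrix cube and may be useful for other relaxations.

\subsection{Related work}

\noindent\textbf{The matrix cube.}
The construction of \cite{BTN} contains Nesterov's $\pi/2$ theorem \cite{Nes} as a special case. It is equivalent to an inclusion of free spectrahedra, and its tightness factors have been studied in that language in \cite{HKMS,PSS,BN,BEKMN}. Convergent hierarchies for robust LMIs and for containment of spectrahedra were developed in \cite{SH,KTT}. We do not propose a new hierarchy. Our contribution is a worst-case guarantee at a fixed level.

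\smallskip
\noindent\textbf{Tensor norms.}
The matrix cube problem amounts to maximizing a trilinear form over one cube and two Euclidean spheres. For trilinear forms in dimension $n$, contraction with random vectors yields the factor $O(\sqrt{n/\log n})$ \cite{KN}. Sum-of-squares analyses with the exponent $1/2$ appear in \cite{BGGLT,HKPT}. Hopkins and Tiegel \cite{HT} obtained polynomial improvements for the related $2\to q$ norms. Tang, Han and Zhang \cite{THZ} derive approximation lower bounds for tensor spectral and cut norms from hard detection problems, with exponent $1/4$ in order three. Our lower bound is a reduction of the same kind.

\smallskip
\noindent\textbf{Reweighting and multiplicativity.}
Reweighting of pseudo-expectations goes back to \cite{BKS14}. Barak, Kothari and Steurer \cite{BKS17} used it, at degree about $\sqrt n$, to make a second moment matrix nearly rank one. Sharper versions are in \cite{AHR,JWX}. Our comparison has a weaker conclusion but holds at constant degree. Its proof combines repeated Cauchy--Schwarz steps, in the style of Gowers \cite{Gow}, with approximate multiplicativity of the injective norm of positive operators. Exact multiplicativity for conjugate pairs of tensors is established in \cite{Conj}. We claim no novelty for the variant that we need (Lemma~\ref{lem:mult}), and we prove it only to keep the paper self-contained.

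\subsection{Organization}
Section~\ref{sec:model} fixes notation and states the problem in normalized form. Section~\ref{sec:method} describes the certificate and the iteration used to analyze it. Section~\ref{sec:theory} states the upper and lower bounds, and Section~\ref{sec:conc} concludes. The proofs are in Appendix~\ref{app:main}, and the supporting lemmas are in Appendix~\ref{app:lemmas}.

\section{The Model}\label{sec:model}

\subsection{Notation and Preliminaries}
We write $|v|$ for the Euclidean norm of a vector, $\|A\|$ for the spectral norm of a matrix, and $\|\cdot\|_\F$ and $\langle\cdot,\cdot\rangle$ for the Frobenius norm and inner product of matrices and tensors. Polynomials are regarded as functions on a cube $\{\pm1\}^N$, and degree means multilinear degree.

A \emph{pseudo-expectation of level $k$} is a linear functional $\pE$ on polynomials of degree at most $2k$ such that $\pE1=1$ and $\pE p^2\ge0$ whenever $\deg p\le k$. It acts entrywise on tensors. We denote the set of these functionals by $\cP_k$. It contains all true expectations, and a functional of higher level restricts to an element of $\cP_k$. We use two standard facts.
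\begin{itemize}
\item \emph{Cauchy--Schwarz.} For vector polynomials $v,w$ of degree at most $k$, we have $(\pE\langle v,w\rangle)^2\le\pE|v|^2\,\pE|w|^2$.
\item \emph{Reweighting.} Let $w$ be a sum of squares of polynomials of degree at most $j\le k$. If $\pE w>0$, then $p\mapsto\pE[wp]/\pE w$ belongs to $\cP_{k-j}$. If $\pE w=0$, then Cauchy--Schwarz gives $\pE[wp]=0$ for $\deg p\le k-j$.
\end{itemize}
We also use Nesterov's theorem \cite{Nes}: if $G,\Gamma\succeq0$ are $m\times m$ and $\Gamma$ has unit diagonal, then $\tr(G\Gamma)\le\frac\pi2\max_{x\in\{\pm1\}^m}x^\top Gx$. Taking $\Gamma=\pE xx^\top$ gives
\begin{equation}\label{eq:nesterov}
\pE|Lx|^2\le\frac\pi2\max_{x\in\{\pm1\}^m}|Lx|^2
\end{equation}
for every linear map $L$ into a Euclidean space and every $\pE$ of level at least one.

\subsection{Linear Matrix Inequalities with Interval Uncertainty}
Throughout, we put
\[
A(x)=\sum_{a=1}^mx_aA_a,\qquad \eta=\max_{x\in\{\pm1\}^m}\|A(x)\|,\qquad n=\min(m,D).
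\]
By convexity it is enough to check \eqref{eq:cube} on $\{\pm1\}^m$. If $A_0\succ0$, a congruence reduces the problem to $A_0=I$. Since $A(-x)=-A(x)$, the largest admissible radius is then $1/\eta$.

In a design problem the matrices depend affinely on a decision vector $\xi$, and one wants
\begin{equation}\label{eq:design}
\mathrm{Opt}(\rho)=\inf\Big\{c^\top\xi:\ A_0(\xi)+\rho\sum_{a=1}^mx_aA_a(\xi)\succeq0\ \text{ for all }x\in[-1,1]^m\Big\}.
\end{equation}

\section{Certification of the Matrix Cube}\label{sec:method}

\subsection{The Semidefinite Certificate}
Let $\cS_k$ be the cone of $D\times D$ matrix polynomials that equal $B(x)^\top B(x)$ on $\{\pm1\}^m$ for some rectangular matrix polynomial $B$ of degree at most $k$. Write $x^S=\prod_{a\in S}x_a$. The elements of $\cS_k$ are exactly the functions $\sum_{|S|,|T|\le k}x^Sx^TQ_{ST}$, where $Q=(Q_{ST})$ is a positive semidefinite matrix with $D\times D$ blocks. The level-$k$ certificate for \eqref{eq:cube} is
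\begin{equation}\label{eq:cert}
A_0+\rho A(x)\in\cS_k .
\end{equation}
It implies \eqref{eq:cube}. It consists of one LMI of order at most $D(m+1)^k$ and linear equations in $Q,A_0,\dots,A_m$. For $A_0=I$ it gives the upper bound
\begin{equation}\label{eq:etak}
\eta_k=\min\{\lambda:\ \lambda I+A(x)\in\cS_k\}\ \ge\ \eta .
\end{equation}

\begin{remark}\label{rem:btn}
For $\rho=1$, the condition of \cite{BTN} asks for matrices $X_a\succeq\pm A_a$ with $\sum_aX_a\preceq A_0$. In that case, on $\{\pm1\}^m$,
\[
A_0+A(x)=\Big(A_0-\sum_aX_a\Big)+\sum_a\Big[\frac{(1+x_a)^2}{4}(X_a+A_a)+\frac{(1-x_a)^2}{4}(X_a-A_a)\Big]\in\cS_1 .
\]
So \eqref{eq:cert} inherits every guarantee known for that condition, including the bound in terms of the rank.
\end{remark}

\begin{remark}\label{rem:time}
The dual of \eqref{eq:etak} ranges over symmetric matrices $L_S$, $|S|\le2k$, with $\tr L_\emptyset=1$ and $(L_{S\triangle T})_{|S|,|T|\le k}\succeq0$. All entries lie in $[-1,1]$. At the point $L_\emptyset=I/D$, $L_S=0$ for $S\ne\emptyset$, the block matrix equals $I/D$. Hence, for fixed $k$ and rational data, the ellipsoid method \cite{GLS} computes $\eta_k$ to any fixed relative accuracy in polynomial time.
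\end{remark}

\subsection{Power Iteration under a Pseudo-Expectation}
By duality, the tightness of \eqref{eq:cert} follows from a bound on $\pE\tr A(x)^{2t}$ for a large constant $t$. Introduce auxiliary variables $y\in\{\pm1\}^D$ and the polynomial maps
\[
u_0=y,\qquad u_{t+1}=A(x)u_t .
\]
If $y$ is uniform and independent of $x$, then $\pE\tr A(x)^{2t}=\tr\pE u_tu_t^\top$. We follow the Frobenius norm of $\pE u_tu_t^\top$ instead of its trace. This costs a factor $\sqrt D$ only once. If $Y$ denotes $\pE u_{t+1}u_{t+1}^\top$ scaled to unit Frobenius norm, then
\begin{equation}\label{eq:testY}
\|\pE u_{t+1}u_{t+1}^\top\|_\F=\pE\big[u_{t+1}^\top YA(x)u_t\big].
\end{equation}
Here $Y$ is a fixed matrix, so $x\mapsto YA(x)$ is a linear map into a Euclidean space, and \eqref{eq:nesterov} applies to it. The fourth root enters through the following estimate.

\begin{proposition}[One step]\label{prop:step}
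Let $v,w$ be polynomial maps from $\{\pm1\}^{m+D}$ to $\R^D$ of degree at most $s$, where $s\ge1$. Let $\pE$ have level at least $2s$, and let $\|Y\|_\F\le1$. Then
\[
\pE\big[v^\top YA(x)w\big]\le2\,n^{1/4}\eta\;\|\pE v^{\otimes4}\|_\F^{1/4}\,\|\pE w^{\otimes4}\|_\F^{1/4}.
\]
\end{proposition}

To close the recursion, the fourth moments on the right must be converted back into second moments.

\section{Theoretical Results}\label{sec:theory}

For a polynomial map $u:\{\pm1\}^N\to\R^D$ and $k\ge\deg u$, define
\[
M_k(u)=\max_{\pE\in\cP_k}\|\pE uu^\top\|_\F .
\]
This quantity is nonincreasing in $k$.

\medskip
\noindent\textbf{Comparison of moments.} The first theorem supplies the conversion.

\begin{theorem}\label{thm:moment}
For all integers $k\ge s\ge1$ and every $\varepsilon\in(0,1)$ there are $k'$ and $C$ with the following property. For all $N$ and $D$, every polynomial map $u:\{\pm1\}^N\to\R^D$ of degree at most $s$, and every $\pE\in\cP_{k'}$,
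\[
\|\pE u^{\otimes4}\|_\F^{1/2}\le C\,D^{\varepsilon}M_k(u).
\]
\end{theorem}

Bounding a Frobenius norm by a trace gives this inequality with $D^{1/2}$ in place of $D^\varepsilon$. The theorem removes that loss at a level that does not depend on $N$ or $D$. Together with Proposition~\ref{prop:step} it controls the whole iteration.

\begin{theorem}\label{thm:trace}
For every integer $t\ge1$ there are $k$ and $C$ such that, for all $m,D$, all symmetric $A_1,\dots,A_m\in\R^{D\times D}$ and every pseudo-expectation of level $k$ on $\{\pm1\}^m$,
\[
\pE\tr A(x)^{2t}\le C\,D^2\,\big(n^{1/4}\eta\big)^{2t}.
\]
\end{theorem}

The power of $D$ does not grow with $t$, so its effect is small after taking the $2t$-th root.

\medskip
\noindent\textbf{Tightness of the certificate.} We can now state the main result.

\begin{theorem}[Upper bound]\label{thm:main}
For every $\varepsilon>0$ there are $k$ and $C$ such that the following holds for all $m,D$ and all symmetric $A_0,\dots,A_m\in\R^{D\times D}$. Let
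\[
\vartheta=C\min(m,D)^{1/4}D^{\varepsilon}.
\]
If $A_0+\vartheta A(x)\succeq0$ for all $x\in[-1,1]^m$, then $A_0+A(x)\in\cS_k$.
\end{theorem}

\begin{corollary}\label{cor:main}
With $k$ and $\vartheta$ as in Theorem~\ref{thm:main}:

\noindent (i) $\eta\le\eta_k\le\vartheta\eta$. Hence $\eta$ can be approximated within $O(\min(m,D)^{1/4}D^\varepsilon)$ in deterministic polynomial time.

\noindent (ii) Replacing the constraint of \eqref{eq:design} by \eqref{eq:cert} gives a semidefinite program of polynomial size. Each of its feasible points is feasible for \eqref{eq:design}, and its value lies between $\mathrm{Opt}(\rho)$ and $\mathrm{Opt}(\vartheta\rho)$.
\end{corollary}

Part (i) is the theorem with $A_0=\vartheta\eta I$, combined with Remark~\ref{rem:time}. Part (ii) is the theorem applied to $A_0(\xi),\rho A_1(\xi),\dots,\rho A_m(\xi)$ for each $\xi$. In terms of $D$ alone, the factor improves from $D^{1/2}$ to $D^{1/4+\varepsilon}$ for every $m$. If $D$ is polynomial in $m$, it also improves from $m^{1/2}$ to $m^{1/4+\varepsilon}$.

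\medskip
\noindent\textbf{Optimality of the exponent.} Let $G$ be an $n\times n\times n$ array of independent standard Gaussians, and let $f,g,h$ be independent and uniform in $\{\pm n^{-1/2}\}^n$. The \emph{tensor PCA conjecture} asserts that for every fixed $\delta>0$, no polynomial-time test distinguishes $G$ from $G+n^{3/4-\delta}f\otimes g\otimes h$ with error probabilities tending to zero. See \cite{MR} for the model and \cite{HKPRSS,KWB} for evidence.

\begin{theorem}[Lower bound]\label{thm:lower}
Assume the tensor PCA conjecture. For no $\varepsilon>0$ is there a polynomial-time algorithm that approximates $\eta$ within $O(\min(m,D)^{1/4-\varepsilon})$, even on instances with $D=2m$.
\end{theorem}

Under this conjecture, Theorems~\ref{thm:main} and~\ref{thm:lower} identify $1/4$ as the optimal exponent for polynomial-time approximation of the matrix cube problem. The upper bound is unconditional.

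\section{Conclusion}\label{sec:conc}

The square root in the matrix cube theorem is a property of the classical relaxation and can be improved by other semidefinite programs of polynomial size. A fixed level of the sum-of-squares hierarchy achieves the fourth root, up to $D^\varepsilon$, and this exponent is optimal if tensor PCA is hard.

Three questions remain. (1) The level $k(\varepsilon)$ comes from a compactness argument. We give no explicit bound on it and make no claim of practical efficiency. (2) The method certifies robust feasibility and estimates $\eta$, but it does not output a sign vector that attains the estimate. (3) The proof uses that two of the three arguments of the trilinear form are Euclidean. It does not cover the problem over three cubes studied in \cite{KN}.

\appendix

\section{Proofs of the Main Results}\label{app:main}

\subsection{Proof of Proposition \ref{prop:step}}

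Define $L:\R^m\to\R^{D^2}$ by $Lx=\mathrm{vec}(YA(x))$, and put $\zeta=\mathrm{vec}(vw^\top)$. We must bound $\pE\langle Lx,\zeta\rangle$. Let $\Gamma=\pE xx^\top$ and $Q=L\Gamma L^\top$.

\medskip
\noindent\textsc{Step I.} \textbf{The spectrum of $Q$.}
On the cube, $|Lx|\le\|Y\|_\F\|A(x)\|\le\eta$. So \eqref{eq:nesterov} gives $\tr Q\le\frac\pi2\eta^2$. Since $Q$ has rank at most $m$,
\[
\tr Q^{1/2}\le(m\tr Q)^{1/2}\le\tfrac\pi2\eta\sqrt m .
\]
Next, $\tr Q^{1/2}$ is the nuclear norm of $L\Gamma^{1/2}=\sum_a(Le_a)(\Gamma^{1/2}e_a)^\top$. Each $\Gamma^{1/2}e_a$ is a unit vector, so $\tr Q^{1/2}\le\sum_a\|YA_a\|_\F$.

Let $g,h$ be independent standard Gaussian vectors in $\R^D$. If $B\neq0$ has singular values $s_i$, then $(\sum_is_i^2h_i^2)^{1/2}\ge\sum_is_i^2|h_i|/\|B\|_\F$. Hence $\E|g^\top Bh|=\sqrt{2/\pi}\,\E|Bh|\ge\frac2\pi\|B\|_\F$. It follows that
\[
\frac2\pi\sum_a\|YA_a\|_\F\le\E\sum_a|g^\top YA_ah|=\E\max_{x\in\{\pm1\}^m}g^\top YA(x)h\le\eta\,\E|Y^\top g|\,\E|h|\le\eta\sqrt D .
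\]
The two bounds give $\tr Q^{1/2}\le\frac\pi2\eta\sqrt n$. By H\"older's inequality $\tr Q^{2/3}\le(\tr Q^{1/2})^{2/3}(\tr Q)^{1/3}$, and so
\begin{equation}\label{eq:Q}
(\tr Q^{2/3})^{3/4}\le(\pi/2)^{3/4}n^{1/4}\eta\le2n^{1/4}\eta .
\end{equation}

\noindent\textsc{Step II.} \textbf{Weighted Cauchy--Schwarz.}
The projection of $Lx$ onto $\ker Q$ has zero second pseudo-moment, so it does not contribute to $\pE\langle Lx,\zeta\rangle$. Taking negative powers of $Q$ on its range,
\[
\big(\pE\langle Lx,\zeta\rangle\big)^2\le\pE|Q^{-1/6}Lx|^2\;\pE|Q^{1/6}\zeta|^2=\tr Q^{2/3}\,\big\langle Q^{1/3},\pE\zeta\zeta^\top\big\rangle\le(\tr Q^{2/3})^{3/2}\,\|\pE\zeta\zeta^\top\|_\F .
\]
The matrices $\pE\zeta\zeta^\top$ and $\pE(v\otimes v)(w\otimes w)^\top$ have the same entries up to rearrangement. Lemma~\ref{lem:block} therefore gives $\|\pE\zeta\zeta^\top\|_\F^2\le\|\pE v^{\otimes4}\|_\F\|\pE w^{\otimes4}\|_\F$. Combining this with \eqref{eq:Q} finishes the proof. \qed

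\subsection{Proof of Theorem \ref{thm:moment}}

For a positive semidefinite operator $P$ on a tensor product of $c$ spaces, called \emph{parties}, put
\begin{equation}\label{eq:nu}
\nu(P)=\max\big\{\tr\big(P\,(Y_1\otimes\dots\otimes Y_c)\big):\ Y_i\succeq0\text{ complex Hermitian},\ \|Y_i\|_\F\le1\big\}.
\end{equation}
For $c=0$ the operator is a scalar and $\nu(P)=P$. Three properties follow directly from the definition.
\begin{itemize}
\item[(N1)] $\nu$ is positively homogeneous and monotone in the semidefinite order.
\item[(N2)] Conjugating one party by an orthogonal projection does not increase $\nu$.
\item[(N3)] Tracing out a party of dimension $d$ multiplies $\nu$ by at most $\sqrt d$.
\end{itemize}
Lemma~\ref{lem:mult} adds that $\nu(P\otimes P)\le16^c\nu(P)^2$ when the two copies of each party are merged.

The plan is as follows. If the theorem fails, the moment tensors of $u$ grow at some positive rate. We take a test tensor that nearly attains this rate and improve it repeatedly, until it exceeds the rate.

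\medskip
\noindent\textsc{Step I.} \textbf{A sequence of counterexamples.}
Suppose that the theorem fails for some $s,k,\varepsilon$. Then for each large integer $\ell$ there are $N,D,u$ and $\pE$ of level $\ell$ with
\[
\|\pE u^{\otimes4}\|_\F^{1/2}>\ell D^\varepsilon M_k(u).
\]
We suppress $\ell$ from the notation. The map $u$ is not identically zero and $\cP_k$ contains the point masses, so $M_k(u)>0$. Rescale $u$ so that $M_k(u)=1$. Each statement below involves a fixed tensor power of $u$ and is asserted for all sufficiently large $\ell$. Thus the level always suffices.

Let $\Sigma_r=\pE(uu^\top)^{\otimes r}$. This is a positive semidefinite matrix with $r$ parties, and it is an unfolding of $\pE u^{\otimes2r}$. Take $Y_1,\dots,Y_r$ as in \eqref{eq:nu}. The matrix $\mathrm{Re}\,Y_i$ is positive semidefinite with Frobenius norm at most one, so $w_i=u^\top Y_iu=u^\top(\mathrm{Re}\,Y_i)u$ is a sum of squares. Reweighting by $w_1\cdots w_{i-1}$ and using $M_k(u)=1$ gives $\pE[w_1\cdots w_i]\le\pE[w_1\cdots w_{i-1}]$. Hence
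\begin{equation}\label{eq:apriori}
\nu(\Sigma_r)\le1,\qquad \|\Sigma_r\|_\F\le\tr\Sigma_r\le D^{r/2},
\end{equation}
where the second bound is the case $Y_i=I/\sqrt D$. For $r=2$ we obtain $\ell D^\varepsilon<\sqrt D$, so $D\to\infty$. Quantities that do not depend on $\ell$ can therefore be absorbed into factors $D^{o(1)}$.

\medskip
\noindent\textsc{Step II.} \textbf{Choice of a spectral threshold.}
Put $\delta=\varepsilon/11$, $J=\lceil2/\delta\rceil$ and $\tau_j=1-j\delta$ for $0\le j\le J$. Let $\Sigma_r^{\le\tau}$ be obtained from $\Sigma_r$ by setting all eigenvalues larger than $D^{\tau r}$ to zero. By a diagonal argument, pass to a subsequence along which $\log_D\|\Sigma_r^{\le\tau_j}\|_\F$ converges in $[-\infty,r/2]$ for all $r$ and $j$. Define
\[
\varphi_j=\sup_{r\ge1}\frac1r\lim_{\ell\to\infty}\log_D\|\Sigma_r^{\le\tau_j}\|_\F,\qquad\gamma=\varphi_0 .
\]
By \eqref{eq:apriori} we have $\Sigma_r^{\le1}=\Sigma_r$. Since $\|\Sigma_2\|_\F\ge D^{2\varepsilon}$, we get $\varepsilon\le\gamma\le1/2$, and
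\begin{equation}\label{eq:gamma}
\|\pE u^{\otimes2r}\|_\F=\|\Sigma_r\|_\F\le D^{\gamma r+o(1)}\qquad\text{for every fixed }r .
\end{equation}
The matrix $\Sigma_r$ has order $D^r$, so $\varphi_J\le\tau_J+1/2\le-1/2$. Thus the inequality $\varphi_j>\gamma-\delta^{J+1-j}$ holds for $j=0$ and fails for $j=J$. Choose $j$ for which it holds at $j$ and fails at $j+1$. Set $\tau=\tau_j\le1$ and $\beta=\delta^{J-j}\le\delta$. Then
\begin{align}
\|\Sigma_r^{\le\tau-\delta}\|_\F&\le D^{(\gamma-\beta)r+o(1)}&&\text{for every fixed }r,\label{eq:low}\\
\|\Sigma_q^{\le\tau}\|_\F&\ge D^{(\gamma-\delta\beta)q}&&\text{for some fixed }q\ge1.\label{eq:q}
\end{align}

\noindent\textsc{Step III.} \textbf{Test tensors.}
Consider a real tensor $\sigma$ whose modes all have dimension $D$, and in which some disjoint groups of modes are marked. Its \emph{marginal} $\omega$ is obtained from $\mathrm{vec}(\sigma)\mathrm{vec}(\sigma)^\top$ by tracing out the unmarked modes. The marked groups are the parties of $\omega$. Define
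\[
a_i=\beta\Big(\delta q-\frac i2\Big),\qquad b_i=(2\gamma-2\delta\beta-\tau)q-\frac{3i}2,\qquad p_i=2^i(2q-i),
\]
and let $i_*=\lfloor2\delta q\rfloor+1$. Note that $i_*\le q$ and that every $p_i$ is even.

\smallskip
\noindent\emph{Claim.} For $0\le i\le i_*$ there is a tensor $\sigma_i$ of order $p_i$, with $\|\sigma_i\|_\F\le1$ and with $q-i$ marked groups of $2^i$ modes each, such that $\sigma_i$ and its marginal $\omega_i$ satisfy
\begin{align}
\langle\sigma_i,\pE u^{\otimes p_i}\rangle&\ge D^{\gamma p_i/2-2^ia_i+o(1)},\label{eq:inv1}\\
\nu(\omega_i)&\le D^{-2^ib_i+o(1)}.\label{eq:inv2}
\end{align}
Since $a_{i_*}<0$, inequality \eqref{eq:inv1} for $i=i_*$ contradicts \eqref{eq:gamma}. So it remains to prove the claim.

For $i=0$, let $Z=\Sigma_q^{\le\tau}$ and $\sigma_0=Z/\|Z\|_\F$. Mark each of the $q$ row modes as a group. Then $\langle\sigma_0,\Sigma_q\rangle=\|Z\|_\F$, so \eqref{eq:q} gives \eqref{eq:inv1}. Also
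\[
\omega_0=Z^2/\|Z\|_\F^2\preceq D^{\tau q-2(\gamma-\delta\beta)q}\,\Sigma_q ,
\]
so (N1) and \eqref{eq:apriori} give \eqref{eq:inv2}.

Now assume the claim for some $i\le2\delta q$. Write $\sigma,\omega,p$ for $\sigma_i,\omega_i,p_i$, and put $r=2^i$ and $c=q-i\ge1$.

\medskip
\noindent\textsc{Step IV.} \textbf{Some group lies below the threshold.}
Let $\Pi$ be the spectral projection of $\Sigma_r$ for the eigenvalues larger than $D^{(\tau-\delta)r}$. By \eqref{eq:gamma},
\[
\|\Pi\|_\F\le D^{-(\tau-\delta)r}\|\Sigma_r\|_\F\le D^{(\gamma-\tau+\delta)r+o(1)} .
\]
Let $\Pi_h$ denote $\Pi$ acting on the $h$-th marked group. By \eqref{eq:inv2},
\[
\|\Pi_1\cdots\Pi_c\,\sigma\|_\F^2=\tr(\omega\,\Pi^{\otimes c})\le\nu(\omega)\|\Pi\|_\F^c\le D^{r[(\gamma-\tau+\delta)c-b_i]+o(1)} .
\]
Using $\gamma\ge11\delta$, $\beta\le1$, $\tau\le1$ and $i\le2\delta q$, we find
\[
(\gamma-\tau+\delta)c-b_i+2a_i=(\delta+4\delta\beta-\gamma)q+\Big(\tau+\frac32-\gamma-\delta-\beta\Big)i\le-6\delta q+\frac52i\le-\delta q .
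\]
Together with \eqref{eq:gamma}, this shows that
\[
|\langle\Pi_1\cdots\Pi_c\,\sigma,\pE u^{\otimes p}\rangle|\le D^{\gamma p/2-ra_i-r\delta q/2+o(1)},
\]
which is negligible compared with \eqref{eq:inv1}. We have
\[
\sigma-\Pi_1\cdots\Pi_c\,\sigma=\sum_{h=1}^c\Pi_1\cdots\Pi_{h-1}(I-\Pi_h)\,\sigma .
\]
So one of the summands, say $\tilde\sigma$ with index $h$, satisfies
\begin{equation}\label{eq:tilde}
\langle\tilde\sigma,\pE u^{\otimes p}\rangle\ge D^{\gamma p/2-ra_i+o(1)} .
\end{equation}
Clearly $\|\tilde\sigma\|_\F\le1$. By (N2), its marginal satisfies $\nu(\tilde\omega)\le\nu(\omega)$.

\medskip
\noindent\textsc{Step V.} \textbf{Doubling along that group.}
Unfold $\tilde\sigma$ into a $D^r\times D^{p-r}$ matrix $S$ whose rows are indexed by group $h$. Then $S=(I-\Pi)S$. Let
\[
W=\big(SS^\top+D^{-r}(I-\Pi)\big)^{1/2}.
\]
Its range is the range of $I-\Pi$. Let $W^+$ be its pseudo-inverse. Then $\|W\|_\F^2\le2$ and $\|W^+\|_\F^2\le D^{2r}$. Define
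\[
\sigma_{i+1}=S^\top W^+S ,
\]
a tensor of order $2(p-r)=p_{i+1}$. Each marked group other than $h$ now occurs twice, and we merge its two copies into one marked group of $2r$ modes. Since $W$ commutes with $SS^\top$ and $W^2\succeq SS^\top$,
\[
\|\sigma_{i+1}\|_\F^2=\tr\big((W^+)^2(SS^\top)^2\big)\le\tr SS^\top\le1 .
\]

Cauchy--Schwarz, applied to $W^{1/2}u^{\otimes r}$ and $(W^+)^{1/2}Su^{\otimes(p-r)}$, gives
\[
\langle\tilde\sigma,\pE u^{\otimes p}\rangle^2\le\tr(W\Sigma_r)\,\langle\sigma_{i+1},\pE u^{\otimes p_{i+1}}\rangle .
\]
By \eqref{eq:low}, $\tr(W\Sigma_r)=\tr(W\Sigma_r^{\le\tau-\delta})\le D^{(\gamma-\beta)r+o(1)}$. With \eqref{eq:tilde} we obtain
\[
\langle\sigma_{i+1},\pE u^{\otimes p_{i+1}}\rangle\ge D^{\gamma(p-r)-2r(a_i-\beta/2)+o(1)} .
\]
This is \eqref{eq:inv1} for $i+1$.

Finally, $\mathrm{vec}(\sigma_{i+1})=(S\otimes S)^\top\mathrm{vec}(W^+)$, and therefore
\[
\mathrm{vec}(\sigma_{i+1})\mathrm{vec}(\sigma_{i+1})^\top\preceq D^{2r}\,(S^\top S)\otimes(S^\top S).
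\]
Tracing out the unmarked modes gives $\omega_{i+1}\preceq D^{2r}P\otimes P$, where $P$ is $\tilde\omega$ with party $h$ traced out. By (N3), $\nu(P)\le D^{r/2}\nu(\omega)$. Lemma~\ref{lem:mult} now yields
\[
\nu(\omega_{i+1})\le16^{c}D^{3r}\nu(\omega)^2\le D^{-2r(b_i-3/2)+o(1)} .
\]
This is \eqref{eq:inv2} for $i+1$. The claim and the theorem follow. \qed

\subsection{Proof of Theorem \ref{thm:trace}}

The case $\eta=0$ is trivial. Otherwise rescale so that $n^{1/4}\eta=1$, and call such an instance normalized. In particular $\eta\le1$. Recall that $u_t=A(x)^ty$ is a polynomial map on $\{\pm1\}^{m+D}$ of degree at most $t+1$. Let $\mu_t$ be the infimum of all $\mu\ge0$ for which there exist $k$ and $C$ such that
\[
M_k(u_t)\le CD^\mu\qquad\text{for all normalized instances, of all sizes }m,D.
\]

\noindent\textsc{Step I.} \textbf{The exponents are finite.}
By Lagrange's identity, applied to each row of $A(x)$, the polynomial $\|A(x)\|_\F^2|u_t|^2-|u_{t+1}|^2$ is a sum of squares. Reweight by $|u_t|^2$ and apply \eqref{eq:nesterov} to $x\mapsto A(x)$. At a level depending only on $t$, this gives
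\[
\pE|u_{t+1}|^2\le\tfrac\pi2D\,\pE|u_t|^2 .
\]
Since $|u_0|^2=D$ and $\|\pE u_tu_t^\top\|_\F\le\pE|u_t|^2$, we conclude that $\mu_t\le t+1$.

\medskip
\noindent\textsc{Step II.} \textbf{The exponents do not increase.}
Fix $t\ge0$ and $\varepsilon\in(0,1)$. Choose $k\ge t+2$ and $C$ such that $M_k(u_j)\le CD^{\mu_j+\varepsilon}$ for $j=t$ and $j=t+1$. Let $k'\ge2(t+2)$ be a level given by Theorem~\ref{thm:moment} for $s=t+2$, this $k$ and this $\varepsilon$. For every $\pE\in\cP_{k'}$, identity \eqref{eq:testY}, Proposition~\ref{prop:step} and Theorem~\ref{thm:moment} give
\[
\|\pE u_{t+1}u_{t+1}^\top\|_\F\le2\,\|\pE u_{t+1}^{\otimes4}\|_\F^{1/4}\|\pE u_t^{\otimes4}\|_\F^{1/4}\le C'D^\varepsilon\big(M_k(u_{t+1})M_k(u_t)\big)^{1/2}.
\]
Hence $\mu_{t+1}\le2\varepsilon+(\mu_t+\mu_{t+1})/2$. As $\mu_{t+1}$ is finite and $\varepsilon$ is arbitrary, $\mu_{t+1}\le\mu_t$. Thus $\mu_t\le\mu_0\le1$ for all $t$.

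\medskip
\noindent\textsc{Step III.} \textbf{The trace.}
By Step II there are $k$ and $C$ with $M_k(u_t)\le CD^{3/2}$. Given $\pE$ of level $k$ on $\{\pm1\}^m$, extend it to $\{\pm1\}^{m+D}$ by averaging over a uniform $y$. The extension also has level $k$, and
\[
\pE\tr A(x)^{2t}=\tr\pE u_tu_t^\top\le\sqrt D\,M_k(u_t)\le CD^2 .
\]
Undoing the normalization proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Let $t\ge1/\varepsilon$ be a power of two. Take $k\ge t$ and a constant $C_0$ from Theorem~\ref{thm:trace}, and set $C=C_0^{1/(2t)}$.

The cone $\cS_k$ is closed. Indeed, the constant coefficient of $\sum x^Sx^TQ_{ST}$ has trace $\tr Q$, so a convergent sequence in $\cS_k$ has bounded matrices $Q$. The hypothesis at $x=0$ gives $A_0\succeq0$, and the hypothesis remains true when a positive multiple of $I$ is added to $A_0$. By closedness we may therefore assume $A_0\succ0$. After a congruence, $A_0=I$. The hypothesis then says that $\eta\le1/\vartheta$.

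Suppose that $I+A(x)\notin\cS_k$. Then there is a linear functional $\cL$ on symmetric matrix polynomials of degree at most $2k$ that is nonnegative on $\cS_k$ and satisfies $\cL(I+A)<0$. For $j\le k$ and all real $z$ we have $\cL((A^j+zI)^2)\ge0$. Hence
\[
\cL(A^j)^2\le\cL(I)\,\cL(A^{2j}).
\]
If $\cL(I)=0$, this gives $\cL(A)=0$, which is impossible. So we may normalize $\cL(I)=1$. Then $\cL(A)<-1$, and repeated use of the last display gives $\cL(A^{2t})>1$.

For any vector $b$,
\[
|b|^2I-bb^\top=\sum_{i<j}(b_ie_j-b_je_i)(b_ie_j-b_je_i)^\top .
\]
Summing over the columns $b$ of $A(x)^t$ shows that $(\tr A^{2t})I-A^{2t}\in\cS_k$. The functional $\pE p=\cL(pI)$ is a pseudo-expectation of level $k$. By Theorem~\ref{thm:trace},
\[
1<\cL(A^{2t})\le\pE\tr A(x)^{2t}\le C_0D^2\big(n^{1/4}/\vartheta\big)^{2t}=D^{2-2t\varepsilon}\le1 .
\]
This is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:lower}}

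We may assume $\varepsilon<1/4$. Given an $n\times n\times n$ array, round its entries to multiples of $1/n$. Let $T_1,\dots,T_n$ be the slices of the rounded array along the first mode, and put
\[
A_a=\begin{pmatrix}0&T_a\\T_a^\top&0\end{pmatrix}.
\]
Then $m=n$, $D=2n$ and $\eta=\max_x\|\sum_ax_aT_a\|$. The rounding changes $\eta$ by at most $n$.

For a fixed sign vector $x$, the matrix $\sum_ax_aG_a$ has independent $N(0,n)$ entries. By the standard Gaussian tail bound, its norm exceeds $4n$ with probability at most $e^{-2n}$. A union bound over $x$ shows that for the array $G$ we have $\eta\le5n$ with probability tending to one.

For the spiked array with $\delta=\varepsilon/2$, choose $x=\sqrt n\,f$. This gives $\eta\ge n^{5/4-\varepsilon/2}-5n$ with probability tending to one. The ratio of the two bounds has order $n^{1/4-\varepsilon/2}$. An approximation within $O(n^{1/4-\varepsilon})$ would therefore distinguish the two cases, contrary to the conjecture. \qed

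\section{Technical Lemmas}\label{app:lemmas}

\begin{lemma}\label{lem:block}
If the real matrix $\begin{pmatrix}U&H\\H^\top&V\end{pmatrix}$ is positive semidefinite, then $\|H\|_\F^2\le\|U\|_\F\|V\|_\F$.
\end{lemma}

\begin{proof}
For $z>0$, both matrices $\begin{pmatrix}zU&\pm H\\ \pm H^\top&V/z\end{pmatrix}$ are positive semidefinite. Their inner product is $z^2\|U\|_\F^2+z^{-2}\|V\|_\F^2-2\|H\|_\F^2$, which is therefore nonnegative. Take the infimum over $z$.
\end{proof}

The next lemma is an approximate form, for positive operators, of the multiplicativity studied in \cite{Conj}. What matters for us is that the constant does not depend on the dimension. The proof averages a tensor network over random graph covers, as in \cite{Von}, and adds the edges one at a time, as in the cavity method \cite{ASS}.

\begin{lemma}\label{lem:mult}
Let $P\succeq0$ act on $(\C^d)^{\otimes c}$. Regard $P^{\otimes p}$ as an operator with $c$ parties of dimension $d^p$. With $\nu$ as in \eqref{eq:nu},
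\[
\nu(P\otimes P)\le16^c\,\nu(P)^2 .
\]
\end{lemma}

\begin{proof}
The case $c=0$ is trivial. Fix an integer $p\ge2$. Put $\alpha=1/(8\sqrt d)$ and
\[
\cX=\{X\in\C^{d\times d}\text{ Hermitian}:\ X\succeq\alpha I,\ \|X\|_\F\le1\},
\]
and equip $\cX$ with normalized Lebesgue measure. For nonzero $U\succeq0$, consider the Frobenius ball of radius $\alpha$ around $\frac58U/\|U\|_\F+2\alpha I$. It lies in $\cX$, and $\tr(UX)\ge\|U\|_\F/2$ on it. Its measure $\kappa\in(0,1]$ depends only on $d$.

Let $F\succeq0$ act on finitely many copies of $\C^d$, called sites. Attach an independent $X_s\in\cX$ to each site, and define
\[
z(X)=\tr\Big(F\bigotimes_sX_s\Big),\qquad Z(F)=\E\,z(X)^p .
\]
Let $\Phi=\sum_ie_i\otimes e_i$. For sites $a\ne b$, the \emph{contraction} $F_{ab}=(\Phi^*\otimes I)F(\Phi\otimes I)$, with $\Phi$ placed on $a$ and $b$, is a positive semidefinite operator on the remaining sites.

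In Steps I and II we assume $F\ne0$, so that $z(X)>0$. Let $\E_F$ be expectation under the law with density $z(X)^p/Z(F)$. Define the unit-trace matrix
\[
\varrho=z(X)^{-1}\Big(\bigotimes_sX_s^{1/2}\Big)F\Big(\bigotimes_sX_s^{1/2}\Big).
\]
Write $\varrho_a$ and $\varrho_{ab}$ for its reductions to one and two sites, and put $\Delta_{ab}=\|\varrho_{ab}-\varrho_a\otimes\varrho_b\|_\F$. The constants $B_1,B_2,B$ below depend only on $d$ and $p$.

\medskip
\noindent\textsc{Step I.} \textbf{Most pairs of sites are nearly uncorrelated.}
We show that for every set $\Lambda$ of sites,
\begin{equation}\label{eq:decor}
\sum_{a\ne b\in\Lambda}\E_F\Delta_{ab}^2\le B_1|\Lambda| .
\end{equation}
Let $O$ be the sum of all transpositions of tensor factors on $(\C^d)^{\otimes p}$. There is a bounded real function $\phi$ on $\cX$ with
\begin{equation}\label{eq:phi}
\E\big[(X^{1/2})^{\otimes p}\,(O-\phi(X)I)\,(X^{1/2})^{\otimes p}\big]=0 .
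\end{equation}
To see this, consider the linear map $\phi\mapsto\E[\phi(X)X^{\otimes p}]$ into the Hermitian operators that commute with all permutations of the factors. Suppose that such an operator $H$ is orthogonal to its range. Choosing $\phi(X)=\tr(HX^{\otimes p})$ shows that this polynomial vanishes on $\cX$, which has nonempty interior. By polarization $H=0$. So the map is onto, and its range contains $\E[(X^{1/2})^{\otimes p}O(X^{1/2})^{\otimes p}]$.

Take $p$ replicas of the whole system. Let $G_a=O-\phi(X_a)I$ act on the $p$ replicas of site $a$, and let $G=\sum_{a\in\Lambda}G_a$. For $a\ne b$,
\[
\E_F\tr(\varrho^{\otimes p}G_aG_b)=Z(F)^{-1}\tr\Big(F^{\otimes p}\bigotimes_s\E H_s\Big),
\]
where $H_s=(X_s^{1/2})^{\otimes p}G_s(X_s^{1/2})^{\otimes p}$ for $s\in\{a,b\}$ and $H_s=X_s^{\otimes p}$ otherwise. This vanishes by \eqref{eq:phi}. Only the diagonal terms remain, so $\E_F\tr(\varrho^{\otimes p}G^2)\le B_1|\Lambda|$.

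Now fix $X$. Let $(E_j)$ be an orthonormal basis of the Hermitian $d\times d$ matrices, so that the transposition of two factors is $\sum_jE_j\otimes E_j$. Let $\bar E_{aj}=E_j-\tr(\varrho_aE_j)I$, acting at site $a$, and let a superscript indicate the replica. Substituting gives
\[
G=g_0I+\sum_lR_l+\sum_{l<l'}R_{ll'},\qquad R_{ll'}=\sum_{a\in\Lambda}\sum_j\bar E_{aj}^{(l)}\bar E_{aj}^{(l')},
\]
where $g_0$ is a scalar and $R_l$ acts only on replica $l$ and has mean zero under $\varrho$. The state $\varrho^{\otimes p}$ is a product over the replicas. So these terms are mutually orthogonal for the inner product $\tr(\varrho^{\otimes p}R^*R')$, and
\[
\tr(\varrho^{\otimes p}G^2)\ge\tr(\varrho^{\otimes p}R_{12}^2)\ge\sum_{a\ne b\in\Lambda}\sum_{j,j'}\big[\tr(\varrho\,\bar E_{aj}\bar E_{bj'})\big]^2=\sum_{a\ne b\in\Lambda}\Delta_{ab}^2 .
\]
In the second inequality we dropped the terms with $a=b$. Each of them is the mean of the square of a Hermitian operator. This proves \eqref{eq:decor}.

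\medskip
\noindent\textsc{Step II.} \textbf{One contraction.}
Put $K=16^p\kappa^{-2}$. We show that
\begin{equation}\label{eq:contract}
Z(F_{ab})\le\big(K+B_2\,\E_F\Delta_{ab}^2\big)Z(F).
\end{equation}
Fix $X_s$ for $s\notin\{a,b\}$. Let $H\succeq0$ be the operator on the sites $a,b$ for which $z(X)=\tr(H(X_a\otimes X_b))$. Then $Z(F_{ab})$ is the mean of $(\Phi^*H\Phi)^p$ over the fixed matrices. Put $\theta=\alpha^2/(8d)$. There are two cases.

Suppose first that $\Delta_{ab}\le\theta$ for some $X_a,X_b\in\cX$, and let $z_0$ be the corresponding value of $z$. Then
\[
H/z_0=U\otimes V+R,\qquad U=X_a^{-1/2}\varrho_aX_a^{-1/2},\quad V=X_b^{-1/2}\varrho_bX_b^{-1/2},\quad\|R\|_\F\le\frac{\theta}{\alpha^2}=\frac1{8d}.
\]
Let $\lambda=\|U\|_\F\|V\|_\F$. Since $\tr(UX_a)=\tr(VX_b)=1$, we have $\lambda\ge1$. Therefore
\[
\Phi^*H\Phi/z_0\le\tr(UV^\top)+d\|R\|\le2\lambda .
\]
For independent $X',X''\in\cX$, with probability at least $\kappa^2$,
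\[
\tr\big(H(X'\otimes X'')\big)/z_0\ge\lambda/4-1/8\ge\lambda/8 .
\]
Hence $(\Phi^*H\Phi)^p\le K\,\E_{X_a,X_b}z(X)^p$.

Otherwise $\Delta_{ab}>\theta$ for all $X_a,X_b\in\cX$. We always have $\Phi^*H\Phi\le d\tr H\le d\alpha^{-2}z(X)$. So in this case
\[
(\Phi^*H\Phi)^p\le(d\alpha^{-2})^p\,\theta^{-2}\,\E_{X_a,X_b}\big[z(X)^p\Delta_{ab}^2\big].
\]
Adding the two bounds and averaging over the remaining sites proves \eqref{eq:contract}.

Now take two disjoint sets of $N$ sites each, and choose $a$ and $b$ uniformly and independently from them. By \eqref{eq:decor} and \eqref{eq:contract},
\begin{equation}\label{eq:avg}
\E_{a,b}\,Z(F_{ab})\le(K+B/N)\,Z(F).
\end{equation}
This also holds, trivially, for $F=0$.

\medskip
\noindent\textsc{Step III.} \textbf{A random network.}
Let $F_0=P^{\otimes L}\otimes(P^\top)^{\otimes L}$. Since $\nu(P^\top)=\nu(P)$, we have $Z(F_0)\le\nu(P)^{2Lp}$. Each party has $L$ sites in the first half and $L$ sites in the second. For each party in turn, contract a uniformly random remaining pair, with one site from each half, until none is left. This produces a uniform element $\pi$ of $(S_L)^c$, where $S_L$ is the symmetric group.

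Since $\Phi^*(U\otimes V^\top)\Phi=\tr(UV)$, the result of all the contractions is the number
\[
T(\pi)=\tr\big(P^{\otimes L}\,\pi(P^{\otimes L})\big)\ge0,
\]
where $\pi$ acts by permuting the $L$ sites of each party. Applying \eqref{eq:avg} at each contraction,
\[
\E_\pi T(\pi)^p\le\nu(P)^{2Lp}\prod_{N=1}^L(K+B/N)^c\le\nu(P)^{2Lp}K^{cL}(eL)^{cB}.
\]

On the other hand, $T(\pi)^p=\tr(\Omega\,\pi(\Omega))$ for $\Omega=(P^{\otimes p})^{\otimes L}$. Averaging over $\pi$ is the orthogonal projection onto the invariant operators. So $\E_\pi T(\pi)^p$ is the squared Frobenius norm of the projection of $\Omega$. If $Y_1,\dots,Y_c$ attain $\nu(P^{\otimes p})$, then $(Y_1\otimes\dots\otimes Y_c)^{\otimes L}$ is invariant and has Frobenius norm at most one. Hence $\E_\pi T(\pi)^p\ge\nu(P^{\otimes p})^{2L}$.

Take $2L$-th roots and let $L\to\infty$. This gives
\[
\nu(P^{\otimes p})\le\kappa^{-c}\,4^{cp}\,\nu(P)^p .
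\]
Finally put $p=2j$. Taking tensor powers of the optimal test matrices shows that $\nu(P\otimes P)^j\le\nu(P^{\otimes2j})$. Since $\kappa$ does not depend on $j$, taking $j$-th roots and letting $j\to\infty$ proves the lemma.
\end{proof}

\end{document}
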